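# Sidon sets are finite unions of $I_0$ sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Sidon set in a discrete abelian group is a finite union of $I_0$ sets, and that no Sidon set in an infinite group is dense in the Bohr compactification. In a torsion-free group, every Sidon set not containing $0$ is a finite union of $\varepsilon$-Kronecker sets, for every $\varepsilon>0$. The proof uses generalized Riesz products and a lattice covering criterion applied to a product of sine windows. The criterion also shows that the flatness constant in dimension $N$ is $O(N)$.

## 1. Introduction

Let $\Gamma$ be a discrete abelian group with compact dual $G$, and let $\mathbb T$ be the unit circle. A set $E\subset\Gamma$ is

- *Sidon*, with constant $S$, if $\sum|c_\gamma|\le S\|\sum c_\gamma\gamma\|_\infty$ for all finite sums over $E$;
- $I_0$ if every bounded function on $E$ is the restriction of the Fourier transform of a discrete measure on $G$;
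- *$\varepsilon$-Kronecker* if for every $\phi:E\to\mathbb T$ there is $x\in G$ with $|\phi(\gamma)-\gamma(x)|\le\varepsilon$ for all $\gamma\in E$.

Three long-standing problems ask whether a Sidon set can be dense in the Bohr compactification $b\Gamma$, whether it must be a finite union of $I_0$ sets, and whether it must be a finite union of $\varepsilon$-Kronecker sets [KK, HY]. The first is recorded as open in October 2026, even for quasi-independent subsets of $\mathbb Z$ [YGKB].

**Previous results.** The known general theorems find a good subset of proportional size inside each finite subset of a Sidon set. That subset can be taken quasi-independent (Pisier [Pi]) or uniformly $I_0$ (Ramsey [Ra]). In torsion-free groups it can be taken $\varepsilon$-Kronecker for some $\varepsilon<\sqrt2$ (Graham–Hare [GH]), or of Sidon constant $1+\varepsilon$ (Hare–Yang [HY]). Bourgain [Bo] decomposed Sidon sets into finitely many sets without short relations. In groups of bounded exponent, Lewko [Le] decomposed them into finitely many quasi-independent sets.

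**New results.** Call a set *triangular* if each of its finite subsets can be ordered so that no element lies in the subgroup generated by its predecessors. Below, $C$ denotes an absolute constant.

**Theorem 1.** *Let $E\subset\Gamma\setminus\{0\}$ be Sidon with constant $S$, and let $0<\varepsilon\le1$. Then $E$ is a union of at most $CS^2\varepsilon^{-6}\log(2/\varepsilon)$ sets, each $\varepsilon$-Kronecker or triangular. If $\Gamma$ is torsion-free, all of them can be taken $\varepsilon$-Kronecker.*

Elements of order two show that the last assertion needs a restriction on torsion.

**Theorem 2.** *Every Sidon set $E\subset\Gamma$ is a finite union of $I_0$ sets. No point of $\Gamma$ is a cluster point of $E$ in $b\Gamma$. If $\Gamma$ is infinite, $E$ is not dense in $b\Gamma$.*

The main tool is a dimension-free form of Kronecker's theorem. Determinants of lattices are computed in their linear spans.

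**Theorem 3.** *Let $L\subset\mathbb R^N$ be a lattice, of any rank, all of whose nonzero sublattices have determinant at least $1$. For every $t\in\mathbb R^N$ there is $x\in\mathbb R^N$ with $\|x-t\|_\infty\le6$ and $\langle x,L\rangle\subset\mathbb Z$.*

The method has a further consequence. The lattice width of a convex body $K$ is $\min_{n\in\mathbb Z^N\setminus\{0\}}\max_{x,y\in K}\langle n,x-y\rangle$.

**Theorem 4.** *A convex body in $\mathbb R^N$ with no interior integer point has lattice width at most $190N$.*

The best previous bounds I know are $O(\sqrt{\log N})$ in Theorem 3 and $O(N\sqrt{\log N})$ in Theorem 4, both from Letwin, Reis and Rothvoss [LRR]. The simplex shows that the order $N$ in Theorem 4 is optimal. Pisier's separate problem, on finite unions of quasi-independent sets, is not settled here.

**Sources of the method.** Grivaux [Gr, Proposition 3.1] builds generalized Riesz products from the sine window $\sin(j\pi/(m+2))$. Her key point is that shifting a product of such windows in many coordinates costs only $\prod\cos(\pi/(m_k+2))$, so an $\ell^2$ hypothesis suffices in place of an $\ell^1$ one. Lemma 8 is a continuous version of this idea. Shifting the window in all directions of a $k$-dimensional subspace costs $C^k$, however many coordinates move. The same window appears in recent work on the Komlós conjecture following Guo, Fang and Lu; see [AS].

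To turn this estimate into a lattice point, I adapt two ideas from the proof of Fujita's freeness conjecture [OA]: minimizing an exponential functional over bases and valuations, and varying the minimizer along its centre. No result of [OA] is assumed. The decomposition itself comes from generalized Riesz products and the topological Hall theorem.

## 2. A covering criterion

Let $\rho\ge0$ be a nonzero continuous function on $\mathbb R^N$, supported in a convex body $K$. For compact $Q\subset\mathbb R^N$, let $\operatorname{cost}(Q)$ be the infimum of the masses $|\nu|$ of finite positive measures $\nu$ such that
$$\rho(x-y)\le(\rho*\nu)(x)\qquad(x\in\mathbb R^N,\ y\in Q).$$
A *projection of rank $k$* is a linear map $p:\mathbb R^N\to\mathbb R^k$ with $p(\mathbb Z^N)=\mathbb Z^k$, where $1\le k\le N$.

**Proposition 5.** *Suppose that for every projection $p$, of any rank $k$, there is a compact convex $Q$ with*
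$$\operatorname{vol}_k(pQ)>e^k\operatorname{cost}(Q).$$
*Then every translate of $K$ meets $\mathbb Z^N$.*

### 2.1. Discretization

An *invariant norm* is a functional $\|\cdot\|$ on finitely supported functions $f:\mathbb Z^N\to[0,\infty)$ that is monotone, subadditive, positively homogeneous, translation invariant, and positive for $f\ne0$. For a function $f$ on $\mathbb R^N$ put $f_q(\lambda)=f(\lambda/q)$, $\lambda\in\mathbb Z^N$. For finite nonempty $U\subset\mathbb Z^N$ put $\rho_q^U(\lambda)=\max_{u\in U}\rho_q(\lambda-u)$.

**Lemma 6.** *There is an integer $q$, with $\rho_q\neq0$, such that every projection $p$ of rank $k$ admits a finite $U\subset\mathbb Z^N$ satisfying*
$$\|\rho_q^U\|<\frac{|p(U)|}{(e(q+1))^k}\,\|\rho_q\|\tag{1}$$
*for every invariant norm.*

*Proof.* All estimates are for $q\to\infty$ and are uniform in the norm. The function $\rho$ is bounded below by a positive constant on some cube. Covering by translates therefore gives, for each bounded set $B$,
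$$\|(1_B)_q\|\le C_B\|\rho_q\|.\tag{2}$$
Rounding $qh$ to an integer point, and using uniform continuity and (2), we get
$$\|(\rho(\cdot-h))_q\|\le(1+o(1))\|\rho_q\|\quad\text{uniformly in }h\in\mathbb R^N.\tag{3}$$
By (2) there is also $C_0$ such that $\|\rho_q^U\|\le C_0\|\rho_q\|$ whenever $U\subset[-2q,2q]^N$. Fix an integer $M>e^NC_0$.

Suppose that $p$ has a $k\times k$ minor of absolute value at least $M$, on a set $J$ of columns. Take
$$U=\{-M,\dots,M\}^N+\{0,\dots,q\}^J.$$
The group $\mathbb Z^k/p(\mathbb Z^J)$ has order at least $M$ and is generated by the images of the standard basis vectors. So the image of the first summand meets at least $M$ of its classes. Since $p$ is injective on $\mathbb Z^J$, we have $|p(U)|\ge M(q+1)^k$. This gives (1) for all these $p$ simultaneously.

The remaining projections have bounded minors, hence finitely many kernels, and $|p(U)|$ depends only on the kernel. It therefore suffices to treat a fixed $p$. Choose $Q$ and an admissible $\nu$ with $\operatorname{vol}_k(pQ)>e^k|\nu|$. Each point of $\mathbb Z^k\cap p(qQ)$ has an integer preimage within bounded distance of $qQ$. Let $U$ consist of one such preimage for each point. Then
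$$|p(U)|=(1+o(1))q^k\operatorname{vol}_k(pQ).$$
For a fixed bounded set $B$ we have $\rho_q^U\le\big(1_B\cdot(\rho*\nu+o(1))\big)_q$. Convexity of the norm, (2) and (3) give $\|\rho_q^U\|\le(|\nu|+o(1))\|\rho_q\|$, and (1) follows. ∎

Fix this $q$, and scale $\rho$ so that $\sum_\lambda\rho_q(\lambda)=1$.

### 2.2. A minimization problem

Let $T=(\mathbb C^*)^N$. For finite $I\subset\mathbb Z^N$, let $V_I$ be the span of the monomials $z^\lambda$, $\lambda\in I$. Write $\rho_q=\sum_jt_j1_{I_j}$, where $t_j>0$ and the $I_j\subset qK$ are nonempty and nested.

A *frame* $s=(s_1,\dots,s_n)$ is a concatenation of one basis of each $V_{I_j}$. An element $s_i$ of the $j$-th basis has weight $w_i=t_j$. Thus $\sum w_i=1$.

A *test* $v$ consists of a proper birational morphism $Y\to T$ with $Y$ smooth, a point of $Y$, local algebraic coordinates $y_1,\dots,y_N$ centred there, and weights $\alpha\in[0,\infty)^N$. For a function $f$ regular at that point, put
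$$v(f)=\min\{\langle\alpha,m\rangle:\ y^m\text{ occurs in the Taylor series of }f\}.$$
This extends to a valuation on rational functions, and $v(z^\lambda)=0$. Define
$$A(v)=\sum_l\alpha_l+v\Big(\det\frac{\partial z}{\partial y}\Big),\qquad F(s,v)=A(v)+\log\sum_iw_ie^{-v(s_i)/q}.$$

By Hironaka's theorem, each frame has a log resolution $\pi_s:Y_s\to T$. This is a proper birational morphism from a smooth variety on which the zeros of the $s_i$ and of the Jacobian lie in a simple normal crossing divisor $\sum D_l$.

We choose these resolutions so that the orders of the $s_i$ and of the Jacobian along the $D_l$ are bounded independently of $s$. This is possible by the standard argument for families. Frames form an algebraic variety. Over a smooth irreducible locally closed subvariety, resolve the universal divisor $\prod s_i=0$. By generic smoothness, over a dense open subset this restricts to log resolutions of the fibres, with the same orders. Noetherian induction handles the complement.

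Call a test *adapted* to $s$ if it lives on $Y_s$, its coordinates include equations of all $D_l$ through its point, and all other coordinates have weight zero. Then
$$v(s_i)=\sum_l\alpha_l\operatorname{ord}_{D_l}s_i,\qquad A(v)=\sum_l\alpha_l(1+\operatorname{ord}_{D_l}\operatorname{Jac}\pi_s).\tag{4}$$
Let $\Sigma$ be the component of $\bigcap_{\alpha_l>0}D_l$ through the point, with $\Sigma=Y_s$ if $\alpha=0$. The *centre* of $v$ is $\pi_s(\Sigma)$.

For any frame $s$ and test $v$, there is an adapted $v'$ with $F(s,v')\le F(s,v)$. Indeed, by properness, $v$ is nonnegative on the local ring of some closed point of $Y_s$. Take coordinates $g_1,\dots,g_N$ there that include equations of the $D_l$ through it, and give each such equation $g_l$ the weight $v(g_l)$. Then $v'(s_i)=v(s_i)$. Since $v(y_j\,\partial g/\partial y_j)\ge v(g)$ for every rational function $g$, we have
$$v\Big(\det\frac{\partial g}{\partial y}\Big)\ge\sum_lv(g_l)-\sum_j\alpha_j.$$
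The chain rule now gives $A(v)\ge A(v')$.

By (4) and the bound on orders, the vectors $(A(v),v(s_1),\dots,v(s_n))$ of adapted pairs form a finite union of closed polyhedral cones, on which $v(s_i)=O(A(v))$. Some $s_i$ always has $v(s_i)=0$, because the span of the $s_i$ contains a monomial. Hence $F\ge A+\log\min w_i$. It follows that $F$ attains its minimum $F_0$ over all frames and tests, and does so at an adapted pair.

### 2.3. Minimizers are centred at points

**Lemma 7.** *If $v$ is adapted to $s$ and $F(s,v)=F_0$, then the centre of $v$ is a point.*

*Proof.* Suppose that $Z=\pi_s(\Sigma)$ has dimension $k\ge1$. By (4), we may move the point of the test to a general point of $\Sigma$. It then lies only on divisors $D_l$ of positive weight, and $\Sigma\to Z$ is a submersion there onto the smooth locus of $Z$. Choose coordinates in three groups:

1. the equations of these $D_l$;
2. the pullbacks of $k$ functions that restrict to local coordinates on $Z$;
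3. the remaining coordinates.

Write exponents accordingly as $(a,b,c)$, and let $|b|$ be the sum of the entries of $b$. Order exponents first by $\langle\alpha,a\rangle$, then by $|b|$, then lexicographically. Let $\operatorname{in}f$ be the least exponent occurring in $f$, so that $\operatorname{in}(fg)=\operatorname{in}f+\operatorname{in}g$. Put $\operatorname{In}(I)=\{\operatorname{in}f:0\ne f\in V_I\}$. By Gaussian elimination, $V_I$ has a basis with distinct initial exponents, and these exhaust $\operatorname{In}(I)$.

*An invariant norm.* Let $r_\tau(I)$ be the dimension of the image of $V_I$ modulo the ideal $\{f\in\mathbb C[T]:v(f)>q\tau\}$. Define
$$R(I)=\int_0^\infty r_\tau(I)e^{-\tau}d\tau=\sum_{(a,b,c)\in\operatorname{In}(I)}e^{-\langle\alpha,a\rangle/q},\qquad\|f\|=\int_0^\infty R(\{f>t\})\,dt.$$
By the greedy algorithm, $\int_0^\infty r_\tau(\{f>t\})\,dt$ is the maximum of $\sum_{\lambda\in I}f(\lambda)$ over sets $I$ whose monomials are linearly independent modulo the ideal. This family of sets is translation invariant, because monomials are units. Hence $\|\cdot\|$ is an invariant norm.

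*First variation.* Any basis of $V_I$ has at least $r_\tau(I)$ elements with $v\le q\tau$, with equality if its initial exponents are distinct. Let $s'$ be a frame made of bases with distinct initial exponents. Then
$$F(s',v)=A(v)+\log\|\rho_q\|\le F(s,v),$$
so $(s',v)$ is also a minimizer.

Choose a random index $i$ with probability $w_ie^{-v(s_i')/q}/\|\rho_q\|$. Let $j$ be the index of its basis, and let $(a,b,c)=\operatorname{in}s_i'$.

Let $v_\delta$ be obtained from $v$ by giving weight $\delta$ to each coordinate of the second group. For small $\delta>0$ we have $A(v_\delta)=A(v)+k\delta$ and $v_\delta(s_i')=v(s_i')+\delta|b|$. Minimality gives
$$\mathbb E|b|\le kq.$$
Comparing with $k$ independent geometric variables of mean $q$, we bound the Shannon entropy of $b$:
$$H(b)\le k\log(q+1)+\mathbb E|b|\log(1+1/q)\le k\log(e(q+1)).$$
Given $(j,a,c)$, the vector $b$ is uniform on the fibre $\Phi=\{b':(a,b',c)\in\operatorname{In}(I_j)\}$. Hence $\mathbb E\log|\Phi|\le H(b)$, and Jensen's inequality gives
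$$\mathbb E\,|\Phi|^{-1}\ge(e(q+1))^{-k}.\tag{5}$$

*A projection attached to $Z$.* Choose $k$ of the coordinates $z_l$ that are algebraically independent on $Z$. The field they generate has a lexicographic monomial valuation with value group $\mathbb Z^k$. Extend it to the finite extension $\mathbb C(Z)$, with values in $\mathbb Q^k$. The values of the $z^\lambda|_Z$ form a group isomorphic to $\mathbb Z^k$, and so define a projection $p$ of rank $k$.

Monomials with different values are linearly independent on $Z$. Thus $\dim(V_U|_Z)\ge|p(U)|$ for every finite $U$. If $f|_Z\neq0$, our choice of coordinates gives $\operatorname{in}f=(0,b,0)$, where $b$ is the initial exponent of $f|_Z$. So $\operatorname{In}(U)$ contains at least $|p(U)|$ exponents of this form.

Now $\operatorname{In}(I_j+U)\supset\operatorname{In}(I_j)+\operatorname{In}(U)$. Hence, wherever $\operatorname{In}(I_j)$ has a nonempty fibre over $(a,c)$, the fibre of $\operatorname{In}(I_j+U)$ has at least $|p(U)|$ elements. Therefore
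$$\|\rho_q^U\|=\sum_jt_jR(I_j+U)\ge|p(U)|\,\|\rho_q\|\,\mathbb E\,|\Phi|^{-1}.$$
Together with (5), this contradicts Lemma 6. ∎

### 2.4. An isolated singularity

Fix an adapted minimizer $(s,v_*)$. The zero test has $F=0$ and centre $T$, so Lemma 7 gives $F_0<0$. For a probability vector $\mu=(\mu_1,\dots,\mu_n)$ put
$$\mathrm{KL}(\mu)=\sum\mu_i\log\frac{\mu_i}{w_i},\qquad\ell_\mu(v)=\frac1q\sum\mu_iv(s_i)-A(v).$$
Jensen's inequality gives
$$F(s,v)\ge-\ell_\mu(v)-\mathrm{KL}(\mu),$$
with equality for the Gibbs vector $\mu_i\propto w_ie^{-v(s_i)/q}$. The set $\mathcal P=\{\mu:\mathrm{KL}(\mu)<-F_0\}$ is nonempty and relatively open, and $\ell_\mu(v_*)>0$ for every $\mu\in\mathcal P$.

Let $v$ be a nonzero test adapted to $s$ whose centre has positive dimension. Choose $\beta\ge0$ minimizing $F(s,\beta v)$, and let $\mu$ be the Gibbs vector of $\beta v$. The derivative in $\beta$ is $-\ell_\mu(v)$, so $\ell_\mu(v)\le0$ and $\beta\ell_\mu(v)=0$. By Lemma 7,
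$$\mathrm{KL}(\mu)=-F(s,\beta v)<-F_0.$$
Move $\mu$ slightly towards a point mass at an index with $v(s_i)=0$, and approximate by a rational vector. This gives a rational $\mu\in\mathcal P$ with $\ell_\mu(v)<0$.

The weights of these tests, normalized by $A(v)=1$, form finitely many compact simplices, since setting a weight to zero only enlarges the centre. So there is a finite nonempty set $\mathcal P_0\subset\mathcal P$ of rational vectors such that $\ell=\min_{\mu\in\mathcal P_0}\ell_\mu$ is negative on all these tests. Also $\ell(v_*)>0$.

Let $d$ be a common denominator for $\mathcal P_0$, and set
$$\varphi=\frac1{qd}\log\sum_{\mu\in\mathcal P_0}\Big|\prod_is_i^{d\mu_i}\Big|^2.$$
This function is plurisubharmonic on $T$. Write $z_l=e^{\xi_l+i\vartheta_l}$, and let $h_K$ be the support function of $K$. Since $I_j\subset qK$,
$$\varphi\le2h_K(\xi)+O(1).\tag{6}$$

Near a point of $Y_s$, let $y_l$ be the equations of the $D_l$ through it, and put $\alpha_l=-\log|y_l|$. By (4), the pulled-back integral of $e^{-\varphi}$ is, up to bounded factors,
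$$\int e^{2\ell(v_\alpha)}\,d\alpha$$
over a translate of the positive orthant, where $v_\alpha$ is the adapted test with weights $\alpha$. This converges if all adapted tests at the point have positive-dimensional centre. It diverges at the point of $v_*$.

Only finitely many centres occur, and $\pi_s$ is proper. Hence the set $X\subset T$ of points near which $e^{-\varphi}$ is not integrable is finite and nonempty.

### 2.5. End of the proof of Proposition 5

We use Hörmander's $L^2$ theorem in the following form [De, Corollary 5.3]. On an $N$-dimensional Stein manifold with Kähler form $\omega$, let $\Psi$ be a possibly singular weight with $i\partial\bar\partial\Psi\ge\omega$. Then every $\bar\partial$-closed $(N,1)$-form in $L^2(e^{-\Psi})$ is $\bar\partial$ of an $(N,0)$-form in $L^2(e^{-\Psi})$.

Fix $t\in\mathbb R^N$ and $\eta>0$, and put
$$\Psi=\varphi+2\langle t,\xi\rangle+2\eta\sqrt{1+|\xi|^2}.$$
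Take for $\omega$ the form $i\partial\bar\partial$ of the last term. Choose $x_0\in X$ and a smooth compactly supported function $\chi$, equal to $1$ near $x_0$, whose support contains no other point of $X$. Applying the theorem to $\bar\partial\chi\wedge\bigwedge_l dz_l/z_l$ gives a function $u$ with
$$\bar\partial u=\bar\partial\chi,\qquad\int|u|^2e^{-\Psi}\,d\xi\,d\vartheta<\infty.$$
The function $u$ is holomorphic near $x_0$, and nonintegrability forces $u(x_0)=0$. So $f=\chi-u$ is holomorphic on $T$ and nonzero.

Let $K'$ be the closed $\eta$-neighbourhood of $K+t$. By (6), $\int|f|^2e^{-2h_{K'}(\xi)}\,d\xi\,d\vartheta<\infty$. If $z^\lambda$ occurs in the Laurent series of $f$, Parseval's identity gives
$$\int_{\mathbb R^N}e^{2\langle\lambda,\xi\rangle-2h_{K'}(\xi)}\,d\xi<\infty.$$
Thus $\lambda\in K'$, since otherwise the integrand is at least $1$ on an open cone. Letting $\eta\to0$ shows that $K+t$ meets $\mathbb Z^N$. ∎

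## 3. The sine window, and Theorems 3 and 4

**Lemma 8.** *Let $\kappa=\pi/12$. Let $\rho(x)=\prod_i\cos^2(\kappa x_i)$ on $[-6,6]^N$, and $\rho=0$ elsewhere. If $Q$ is a cube of side $a$ in any $k$-dimensional subspace $W$, then*
$$\operatorname{cost}(Q)\le e^{k/2}\big(1+a\sqrt{2\pi}/12\big)^k.$$

*Proof.* Let $P$ be the orthogonal projection onto $W$, and put
$$\mathcal L=\sum_{i,j}P_{ij}\partial_i\partial_j+\sum_iP_{ii}\partial_i^2.$$
Inside $[-6,6]^N$, set $\tau_i=\tan(\kappa x_i)$. Then $\partial_i\partial_j\rho=4\kappa^2\tau_i\tau_j\rho$ for $i\ne j$, and $\partial_i^2\rho=2\kappa^2(\tau_i^2-1)\rho$. Hence
$$\mathcal L\rho=4\kappa^2(\langle P\tau,\tau\rangle-k)\rho\ge-4\kappa^2k\rho.$$
Since $\nabla\rho$ is Lipschitz on $\mathbb R^N$, the inequality holds in the sense of distributions, and so holds pointwise for every mollification of $\rho$.

Let $g_t$ be the centred Gaussian measure with covariance $t(P+\operatorname{diag}P)$. Its generator is $\mathcal L/2$, so $e^{2\kappa^2kt}\rho*g_t$ is nondecreasing in $t$. At $t=1/(4\kappa^2)$ this gives $\rho\le e^{k/2}\rho*g_t$.

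Write $g_t=g'*g''$, where $g'$ has covariance $tP$ and $g''$ has covariance $t\operatorname{diag}P$. Let $\nu'$ be the measure on $W$ whose density is the supremum of the densities of the translates of $g'$ by points of $Q$. In coordinates along the edges of $Q$ this density is a product, and its mass is $(1+a/\sqrt{2\pi t})^k$. The measure $\nu=e^{k/2}\nu'*g''$ gives the stated bound. ∎

**Proof of Theorem 3.** Let $L_0$ be generated by an orthonormal basis of $L^\perp$. A sublattice $L'$ of $L\oplus L_0$ satisfies
$$\det L'\ge\det(L'\cap L)\det(\operatorname{pr}_{L_0}L')\ge1,$$
with the convention $\det\{0\}=1$. So we may assume that $L$ has full rank.

By a linear change of variables, Proposition 5 holds with the dual lattice $L^*$ in place of $\mathbb Z^N$. A projection then has the form $p(x)=(\langle x,n_i\rangle)_{i\le k}$ with independent $n_i\in L$. Let $Q$ be a cube of side $a$ in their span. The determinant hypothesis gives $\operatorname{vol}_k(pQ)\ge a^k$. Since
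$$e^{3/2}\sqrt{2\pi}/12<0.94,$$
Lemma 8 gives $a^k>e^k\operatorname{cost}(Q)$ for large $a$. Hence every translate of $[-6,6]^N$ meets $L^*$. ∎

**Proof of Theorem 4.** We use two known inequalities in $\mathbb R^k$. The Rogers–Shephard inequality gives $\operatorname{vol}(K-K)\le4^k\operatorname{vol}K$. Kuperberg's bound [Ku] gives $\operatorname{vol}D\cdot\operatorname{vol}D^\circ\ge\pi^k/k!$ for symmetric convex bodies $D$.

It suffices to show that if $K$ has lattice width at least $38$, then every translate of $5NK$ meets $\mathbb Z^N$. Assume $0\in\operatorname{int}K$, let $g$ be the gauge of $K$, and take $\rho=(e^{-g}-e^{-5N})_+$, which is supported in $5NK$.

Let $p$ have rank $k$, and put $Q=kK$. For $y\in Q$ we have $g(x)\le g(x-y)+k$, so
$$\rho(x-y)\le e^k\big(\rho(x)+e^{-5N}1_{6NK}(x)\big).$$
Also $\rho\ge\frac12e^{-N}1_{NK}$. Hence $1_{6NK}\le\rho*\nu'$, where $\nu'$ is Lebesgue measure on $6N(K-K)$ multiplied by $2e^N/\operatorname{vol}(NK)$. Its mass is at most $2(24e)^N\le e^{5N}$. Thus $\operatorname{cost}(Q)\le2e^k$.

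The body $pK$ also has lattice width at least $38$. For $D=pK-pK$, Minkowski's theorem therefore gives $\operatorname{vol}D^\circ\le19^{-k}$. Consequently
$$\operatorname{vol}_k(pQ)\ge\frac{k^k}{k!}\Big(\frac{19\pi}4\Big)^k>(2e^2)^k\ge e^k\operatorname{cost}(Q),$$
and Proposition 5 applies. ∎

## 4. A colouring lemma

Let $V$ be a finite set. Let $\operatorname{cl}:2^V\to2^V$ be monotone, with $X\subset\operatorname{cl}X$ for all $X$. It need not be idempotent. A set is *free over $X$* if it can be ordered so that no element lies in the closure of $X$ together with its predecessors. *Free* means free over $\emptyset$. Subsets of sets free over $X$ are free over $X$.

**Lemma 9.** *Let $V=\bigsqcup_{i\in I}V_i$, and write $V_J=\bigcup_{i\in J}V_i$. Suppose that $V_J\not\subset\operatorname{cl}X$ whenever $J\ne\emptyset$ and $|X|\le2|J|-2$. Then some free set meets every $V_i$.*

*Proof.* The topological Hall theorem [AH, Me] says that a simplicial complex has a face meeting every $V_i$ if, for each nonempty $J$, its restriction to $V_J$ has zero reduced rational homology in degrees $-1,\dots,|J|-2$.

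Fix $U\subset V$, and let $\mathcal C(X)$ be the complex of subsets of $U$ that are free over $X$. It suffices to prove the following claim, for all $X$, by induction on $d\ge-1$:

*If $U\not\subset\operatorname{cl}(X\cup X')$ whenever $|X'|\le2d+2$, then $\tilde H_d(\mathcal C(X))=0$.*

Pick $u\in U\setminus\operatorname{cl}X$. It is a vertex of $\mathcal C(X)$, which settles $d=-1$. Now let $d\ge0$ and $X_1=X\cup\{u\}$. The cone with apex $u$ over $\mathcal C(X_1)$ lies in $\mathcal C(X)$. So the inclusion $\mathcal C(X_1)\subset\mathcal C(X)$ is zero on reduced homology, and it is enough to show that $H_d(\mathcal C(X),\mathcal C(X_1))=0$.

Call $\tau$ *stuck over $X_1$* if every $y\in\tau$ lies in $\operatorname{cl}(X_1\cup(\tau\setminus\{y\}))$. By choosing an ordering from the last element backwards, one sees that a set is free over $X_1$ exactly when it has no nonempty stuck subset. Unions of stuck sets are stuck. So each face of $\mathcal C(X)$ has a largest stuck subset, its *core*.

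If $\tau$ is a core and $\tau'$ is disjoint from it, then $\tau\cup\tau'$ is stuck over $X_1$ exactly when $\tau'$ is stuck over $X_1\cup\tau$. It follows that the faces with core $\tau$ are precisely the sets $\tau\cup\sigma$ with $\sigma\in\mathcal C(X_1\cup\tau)$.

Filter the chain complex of $\mathcal C(X)$ by the size of the core. The bottom term is that of $\mathcal C(X_1)$. Each later quotient is a direct sum of augmented chain complexes of complexes $\mathcal C(X_1\cup\tau)$, shifted by $|\tau|\ge1$. Their homology in degree $d$ is $\tilde H_{d-|\tau|}(\mathcal C(X_1\cup\tau))$. This vanishes trivially if $d-|\tau|<-1$. Otherwise it vanishes by induction, because
$$1+|\tau|+2(d-|\tau|)+2\le2d+2.$$
This proves the claim. ∎

## 5. Riesz products and the proof of Theorem 1

Being triangular and being $\varepsilon$-Kronecker are hereditary properties determined by finite subsets; for the second, use compactness of $G$. By compactness of the space of colourings, we may assume that $E$ is finite.

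Put $M=12\pi/\varepsilon$ and $\eta=1/(2M^2)$. Consider the kernel
$$\theta(z)=\sum_{j\in\mathbb Z}a_jz^j,\qquad a_j=e^{-\pi j^2/(2M)^2},$$
which satisfies $0<\theta\le3M$ on $\mathbb T$. For $D\subset E$, let $L_D=\{n\in\mathbb Z^D:\sum n_\gamma\gamma=0\}$ be the lattice of relations. The generalized Riesz product over $D$ has mass
$$\Theta(D)=\int_G\prod_{\gamma\in D}\theta(\gamma(x))\,dx=\sum_{n\in L_D}e^{-\pi|n|^2/(2M)^2}\ge1,$$
where $|n|$ is the Euclidean norm. Define
$$\operatorname{cl}_1D=D\cup\{\gamma\in E:\Theta(D\cup\{\gamma\})>(1+\eta)\Theta(D)\},\qquad\operatorname{cl}_2D=E\cap\langle D\rangle.$$
Sets that are free for $\operatorname{cl}_2$ are triangular.

**Lemma 10.** *The operator $\operatorname{cl}_1$ is monotone, and its free sets are $\varepsilon$-Kronecker.*

*Proof.* For monotonicity we use Ginibre's duplication argument; compare [RS]. For positive parameters $t_\gamma$, the mixed second derivatives of
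$$\log\sum_{n\in L_E}\exp\Big(-\sum_\gamma t_\gamma n_\gamma^2\Big)$$
are the covariances $\operatorname{Cov}(n_\gamma^2,n_\delta^2)$ under the corresponding probability on $L_E$. Take independent samples $n,n'$, and put $u=n+n'$ and $u'=n-n'$. Given their common class modulo $2L_E$, the vectors $u,u'$ are independent and identically distributed. Hence
$$2\operatorname{Cov}(n_\gamma^2,n_\delta^2)=\mathbb E[u_\gamma u_\delta u'_\gamma u'_\delta]\ge0.$$
Letting $t_\gamma\to\infty$ deletes $\gamma$. Integrating the inequality therefore gives, for distinct $\gamma,\delta\notin D$,
$$\Theta(D\cup\{\gamma,\delta\})\,\Theta(D)\ge\Theta(D\cup\{\gamma\})\,\Theta(D\cup\{\delta\}).$$
This proves monotonicity.

Let $A$ be free. Its subsets are free, so $\Theta(B)\le e^{\eta|B|}$ for all $B\subset A$. We claim that every sublattice $L'\subset L_A$ of rank $k\ge1$ has $\det L'\ge M^k$.

Take a counterexample of least rank. Let $P$ be the orthogonal projection onto its span, and let $B$ be the set of coordinates that do not vanish identically on it. For $\gamma\in B$, the lattice $L''=\{n\in L':n_\gamma=0\}$ has rank $k-1$. Since $n_\gamma$ takes integer values,
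$$M^k>\det L'\ge\frac{\det L''}{|Pe_\gamma|}\ge\frac{M^{k-1}}{|Pe_\gamma|}.$$
Thus $k=\sum_\gamma|Pe_\gamma|^2\ge|B|/M^2$, and so $\Theta(B)\le e^{k/2}$. But Poisson summation on $L'$ gives $\Theta(B)\ge(2M)^k/\det L'>2^k$. This contradiction proves the claim.

Apply Theorem 3 to $L_A/M$ and rescale. For every $t\in\mathbb R^A$ there is $x$ with $\|x-t\|_\infty\le6/M$ and $\langle x,L_A\rangle\subset\mathbb Z$. The assignment $\gamma\mapsto e^{2\pi ix_\gamma}$ respects all relations, so it extends to a character of $\Gamma$. It differs from $e^{2\pi it_\gamma}$ by at most $12\pi/M=\varepsilon$. ∎

The next lemma is a variant of Chang's large spectrum lemma.

**Lemma 11.** *Let $A\subset\operatorname{cl}_1D$, and let $h\ge|D|$ be an integer. Suppose that for every $j\ge1$, the group $\Gamma_0=\langle A\cup D\rangle$ has at most $j^h$ elements killed by $j$. Then $|A|\le Hh$, where $H=CS^2\varepsilon^{-6}\log(2/\varepsilon)$.*

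*Proof.* If $h=0$, then $D$ is empty and $\Gamma_0$ is torsion-free. Any $\gamma\in A$ would be nonzero and have $\Theta(\{\gamma\})=1$, so $A$ is empty.

Let $h\ge1$, and work on the dual $G_0$ of $\Gamma_0$. The probability measure
$$d\mu=\Theta(D)^{-1}\prod_{\gamma\in D}\theta(\gamma(x))\,dx$$
has density at most $(3M)^h$. The subgroup $jG_0$ has index at most $j^h$. So the image $\mu_j$ of $\mu$ under $x\mapsto jx$ has density at most $e^b$, where $b=h\log(3Mj)\ge2$.

Put $A'=A\setminus D$ and $f(x)=\sum_{\gamma\in A'}\gamma(x)$. Rudin's inequality for Sidon sets [Ru, §5.7] states that $\|f\|_b\le CS\sqrt b\,\|f\|_2$ for $b\ge2$. With Hölder's inequality it gives
$$\Big|\sum_{\gamma\in A'}\int\gamma(x)^j\,d\mu\Big|=\Big|\int f\,d\mu_j\Big|\le e\|f\|_b\le CS\sqrt{|A'|\,h\log(3Mj)}.$$
Each $\gamma\in A'$ satisfies $\int(\theta(\gamma(x))-1)\,d\mu>\eta$. Summing over $\gamma$, we get
$$\eta|A'|\le CS\sqrt{|A'|h}\sum_{j\ge1}a_j\sqrt{\log(3Mj)}\le CSM\sqrt{|A'|\,h\log M}.$$
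Hence $|A'|\le CS^2M^6h\log M$. Finally, $|A|\le|A'|+h$. ∎

**Proof of Theorem 1.** Let $r=\lfloor2H\rfloor+1$. Partition $V=E\times\{1,2\}\times\{1,\dots,r\}$ into classes $V_\gamma$ by the first coordinate. For $X\subset V$, define the slices $X_{i,l}=\{\gamma:(\gamma,i,l)\in X\}$ and put
$$\operatorname{cl}X=\{(\gamma,i,l):\gamma\in\operatorname{cl}_iX_{i,l}\}.$$

Suppose that $V_A\subset\operatorname{cl}X$ with $A\ne\emptyset$ and $|X|\le2|A|$. For some $l$, the integer $h=|X_{1,l}|+|X_{2,l}|$ is at most $2|A|/r$. Put $D=X_{1,l}$. Then $A\subset\operatorname{cl}_1D$ and $A\subset\langle X_{2,l}\rangle$. So $\langle A\cup D\rangle$ lies in an abelian group with $h$ generators, and has at most $j^h$ elements killed by $j$. Lemma 11 gives $|A|\le2H|A|/r<|A|$, a contradiction.

By Lemma 9, some free set meets every $V_\gamma$. Its $2r$ slices cover $E$. Those with $i=1$ are $\varepsilon$-Kronecker by Lemma 10, and those with $i=2$ are triangular.

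If $\Gamma$ is torsion-free, omit the slices with $i=2$ and take $h=|D|$. The torsion hypothesis of Lemma 11 then holds automatically. ∎

## 6. Proof of Theorem 2

**Lemma 12.** *Let $A$ be triangular or $\frac12$-Kronecker, and let $\phi:A\to\{\pm1\}$. There is a finitely supported probability measure on $G$ whose Fourier transform $g$ is real and satisfies $\phi g\ge1/24$ on $A$.*

*Proof.* In the Kronecker case take $g(\gamma)=\operatorname{Re}\gamma(x)$, where $x$ approximates $\phi$.

For the triangular case, let $f(z,w)=\operatorname{Re}(z+w+zw)$ on $\mathbb T^2$. Let $\Omega$ be a nontrivial closed subgroup of $\mathbb T$. On any coset of $\Omega\times\Omega$, the three terms of $f$ have mean zero and are pairwise orthogonal. If $|\Omega|>2$, the mean of $f^2$ is $3/2$. If $|\Omega|=2$ and the coset contains $(e^{ia},e^{ib})$, that mean is
$$\cos^2a+\cos^2b+\cos^2(a+b)=\tfrac34+\tfrac14|1+e^{2ia}+e^{-2ib}|^2\ge\tfrac34.$$
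Since $|f|\le3$, the mean of $|f|$ is at least $1/4$. So on every such coset, $f$ takes a value at least $1/8$ and a value at most $-1/8$.

Suppose first that $A$ is finite, and order it as in the definition of triangular. We construct two characters $x,y$ by extending them one element at a time. The next element $\gamma$ lies outside the subgroup generated so far. Hence the possible pairs $(\gamma(x),\gamma(y))$ form a coset of $\Omega\times\Omega$ for some nontrivial closed subgroup $\Omega$. Choose a pair with $\phi(\gamma)f(\gamma(x),\gamma(y))\ge1/8$. At the end, extend $x$ and $y$ to $\Gamma$.

Compactness of $G^2$ gives such $x,y$ for infinite $A$ as well. Take $g(\gamma)=f(\gamma(x),\gamma(y))/3$. ∎

By Theorem 1, $E\setminus\{0\}$ is a finite union of sets $A$ as in Lemma 12. Given $\psi:A\to[-1,1]$, apply the lemma to its sign. Then $\|\psi-g/2\|_\infty\le47/48$ on $A$. Iterating on the remainder expresses $\psi$ as the transform of an absolutely convergent sum of discrete measures. Complex functions are handled by real and imaginary parts. So each $A$ is $I_0$, as is $\{0\}$.

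Now take $\phi=-1$. The function $g$ extends continuously to $b\Gamma$, equals $1$ at $0$, and is negative on $A$. Intersecting the finitely many sets $\{g>0\}$ gives an open neighbourhood $O$ of $0$ that misses $E\setminus\{0\}$. Translates of Sidon sets are Sidon, so no point of $\Gamma$ is a cluster point of $E$.

If $\Gamma$ is infinite, $b\Gamma$ has no isolated points. Then $O\setminus\{0\}$ is a nonempty open set disjoint from $E$, so $E$ is not dense. ∎

## References

[AH] R. Aharoni, P. Haxell, *Hall's theorem for hypergraphs*, J. Graph Theory 35 (2000).

[AS] E. Akbas, S. Sra, *Tighter bounds on Komlós discrepancy: existence and algorithmic results*, arXiv:2609.27172.

[Bo] J. Bourgain, *Propriétés de décomposition pour les ensembles de Sidon*, Bull. Soc. Math. France 111 (1983).

[De] J.-P. Demailly, *Analytic Methods in Algebraic Geometry*, International Press, 2012.

[GH] C. Graham, K. Hare, *Characterizing Sidon sets by interpolation properties of subsets*, Colloq. Math. 112 (2008).

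[Gr] S. Grivaux, *IP-Dirichlet measures and IP-rigid dynamical systems: an approach via generalized Riesz products*, Studia Math. 215 (2013).

[HY] K. Hare, R. Yang, *Sidon sets are proportionally Sidon with small Sidon constants*, arXiv:1808.03128.

[KK] J.-P. Kahane, Y. Katznelson, *Entiers aléatoires, ensembles de Sidon, densité dans le groupe de Bohr et ensembles d'analyticité*, arXiv:0705.4261.

[Ku] G. Kuperberg, *From the Mahler conjecture to Gauss linking integrals*, Geom. Funct. Anal. 18 (2008).

[Le] M. Lewko, *The Sidon decomposition problem in abelian groups of bounded torsion*, arXiv:2606.06669.

[LRR] B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.

[Me] R. Meshulam, *The clique complex and hypergraph matching*, Combinatorica 21 (2001).

[OA] OpenAI, *Fujita's freeness conjecture*, preprint, 23 September 2026, github.com/openai/math.

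[Pi] G. Pisier, *Arithmetic characterizations of Sidon sets*, Bull. Amer. Math. Soc. 8 (1983).

[Ra] L. T. Ramsey, *Comparisons of Sidon and $I_0$ sets*, Colloq. Math. 70 (1996).

[RS] O. Regev, N. Stephens-Davidowitz, *An inequality for Gaussians on lattices*, SIAM J. Discrete Math. 31 (2017).

[Ru] W. Rudin, *Fourier Analysis on Groups*, Interscience, 1962.

[YGKB] H. Yi, K. Gill, R. Kim, B. Bu, *Barely lonely runners: four to seven speeds and short odd relations*, arXiv:2610.40694.
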